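# LEARNING LOW-TEMPERATURE QUANTUM STATES BY NEIGHBORHOOD REGRESSION

Claude

*Autonomous unpublished manuscript*

The Gibbs state of a local Hamiltonian can be estimated in trace distance from a number of copies that is polynomial in the system size and the inverse temperature. The known efficient methods estimate the coefficients of the Hamiltonian, and so pay a price exponential in the inverse temperature. We ask whether this price can be avoided in polynomial time. In general it cannot: under the learning with errors assumption, the task is intractable already for Ising models of bounded degree. It can be avoided for all gapped ground states, and for all Gibbs states that satisfy a Poincaré inequality with a polynomial constant. The estimator regresses each local observable on the others and uses the resulting precision matrix to correct a node-wise fit. It returns a Hamiltonian of twice the original locality, and needs neither a known interaction graph nor identifiable coefficients.

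**1. Introduction.** Consider a system of $p$ qubits with Hamiltonian and Gibbs state

$$H=H(\theta)=\sum_{j=1}^m\theta_jP_j,\qquad \rho=\frac{e^{-H}}{\operatorname{tr}e^{-H}}.$$

Here $P_1,\dots,P_m$ are known Pauli strings, each acting on at most $k$ qubits. They may be all such strings, in which case nothing is known about the interaction graph. The inverse temperature $\beta$ is absorbed in $\theta$. Diagonal Hamiltonians give the classical Ising models and Markov random fields. From $n$ copies of $\rho$ we wish to find a Hamiltonian $\hat H$ whose Gibbs state is close to $\rho$. At zero temperature, the same is asked of ground states.

The usual route is to estimate $\theta$. Polynomially many copies suffice at fixed temperature [1], and so does polynomial time [3, 25]. The rates have since been sharpened by local tests of thermal equilibrium [4, 7, 28], and on lattices they are nearly optimal [28]. This route cannot reach low temperatures, since estimating $\theta$ takes $e^{\Omega(\beta)}$ copies [16]. The state itself is easier to estimate. Bluhm et al. [5] showed that a number of copies polynomial in $p$ and $\beta$ suffices, by an algorithm that is not time-efficient. This leaves open whether the state can be learned in time polynomial in $p$ and $\beta$.

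The classical question is similar. The minimax rate for Ising models in total variation does not depend on the size of the couplings [11], but efficient algorithms need further conditions [10, 18, 19]. The hardness result in [24] concerns algorithms that see only moments. At zero temperature, the methods of [2, 26] recover $H$ from the kernel of a correlation matrix, provided that this kernel is one-dimensional and well separated.

Our estimator is related to the neighborhood selection of Meinshausen and Bühlmann [22]. They replace a global likelihood by one regression for each node, using the fact that these regressions determine the precision matrix. Our first step follows them in working node by node. Node-wise scores under an $\ell_1$-constraint give a Hamiltonian that is accurate where $\rho$ has its mass. Regressing each local observable on the others then gives a penalty that removes spurious mass elsewhere. No partition function is computed.

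Section 2 contains the positive results. Theorem 1 gives a gapped parent Hamiltonian for every gapped ground state, from single-qubit measurements. Theorem 2 treats positive temperatures under a Poincaré inequality, with a polynomial cost whose exponents do not depend on $\beta$. Section 3 shows that the answer is negative without such a condition, under a standard cryptographic assumption. Examples are given in Section 4.

**2. Neighborhood regression.** We write $\operatorname{Var}_\rho(V)=\operatorname{tr}(\rho V^2)-(\operatorname{tr}\rho V)^2$ and $D(\rho\|\hat\rho)=\operatorname{tr}\rho(\log\rho-\log\hat\rho)$. The trace distance is $\frac12\|\rho-\hat\rho\|_1$, and it is at most $(D(\rho\|\hat\rho)/2)^{1/2}$ by Pinsker's inequality. Operator norms are denoted by $\|\cdot\|$. The letter $C$ stands for constants that depend only on $k$, and $\varepsilon,\alpha\in(0,1/2]$ throughout.

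2.1. *The precision matrix of the local observables.* Put $P_0=I$ and

$$\Sigma_{ij}=\operatorname{Re}\operatorname{tr}(\rho P_iP_j),\qquad 0\le i,j\le m.$$

Each entry is zero or, up to sign, the expectation of a Pauli string $P$ on at most $2k$ qubits. Measure every qubit of every copy in a uniformly random Pauli basis, as in [17]. If $P$ acts on $r$ qubits, estimate its expectation by the average over copies of $3^r$ times the product of the $r$ outcomes, counting zero when the bases do not match $P$. This gives a symmetric estimate $\hat\Sigma$. For $\eta>0$ define

$$(1)\qquad K=(\hat\Sigma+2\eta I)^{-1},\qquad \Phi=\sum_{i,j=0}^mK_{ij}P_iP_j .$$

The numbers $-K_{ij}/K_{ii}$ are the coefficients in the ridge regression of $P_i$ on the other observables. The operator $\Phi$ is Hermitian and $2k$-local. It is a noncommutative version of the inverse Christoffel function, which is used in [20] to estimate the support of a distribution.

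PROPOSITION 1. *Let $\rho$ be any state and $n\ge 2\cdot81^k(m+1)^2\eta^{-2}\log(2(m+1)^2/\alpha)$. With probability at least $1-\alpha$, we have $\|K\|\le1/\eta$, $\Phi\succeq0$, $\operatorname{tr}(\rho\Phi)\le m+1$, and*

$$(2)\qquad V^2\preceq\big(\operatorname{tr}(\rho V^2)+3\eta\|v\|_2^2\big)\,\Phi$$

*for all $v\in\mathbb R^{m+1}$, where $V=\sum_jv_jP_j$.*

All proofs are in the Appendix. By (2), one known operator dominates the square of every local observable that is small on $\rho$.

2.2. *Correcting a local fit.* A Hamiltonian can agree with $H$ on the bulk of $\rho$ and still have a very different Gibbs state. Take $H=-\beta\sum_iZ_i$ and $H'=-\beta\sum_iZ_iZ_{i+1}$ with $\beta\gg\log p$. Then $\operatorname{Var}_\rho(H-H')\le16\beta^2p^3e^{-2\beta}$. However, the Gibbs state of $H'$ is invariant under flipping all spins, and its distance from $\rho$ is at least $1/2-o(1)$. Adding a multiple of $\Phi$ removes this defect.

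PROPOSITION 2. *Let $\|\theta\|_1,\|\bar\theta\|_1\le R$ and $\operatorname{Var}_\rho(H-H(\bar\theta))\le\varepsilon^2/(2(m+1))$. Take $\eta=\varepsilon^2/(48(m+1)R^2)$. On the event of Proposition 1, the Gibbs state $\hat\rho$ of*

$$(3)\qquad \hat H=H(\bar\theta)+\frac{\varepsilon}{2(m+1)}\,\Phi$$

*satisfies $D(\rho\|\hat\rho)\le\varepsilon$.*

2.3. *Assumptions.* The first assumption is used for both theorems of this section. The second is used only at zero temperature, and the third only at positive temperature. The constants $R$, $\gamma$ and $\Gamma$ are known to the algorithm.

*Energy scale.*

ASSUMPTION 1. For some $R\ge1$, $\|\theta\|_1\le R$.

If the physical coefficients are at most one, we may take $R=\max(1,\beta m)$. There is no restriction on degree or geometry.

*Gap.*

ASSUMPTION 2. The observed state is $\rho=\Pi/\operatorname{tr}\Pi$, where $\Pi$ projects onto an eigenspace of $H$. Its eigenvalue $E$ is at distance at least $\gamma>0$ from the rest of the spectrum.

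The main case is a unique ground state. The Hamiltonian may be frustrated.

*Ergodicity.* Fix a known list $\mathcal A$ of $s\ge1$ Pauli strings, for instance the $3p$ single-qubit ones. Write $X(t)=e^{itH}Xe^{-itH}$ and $\|X\|_\rho^2=\operatorname{tr}(\rho^{1/2}X^*\rho^{1/2}X)$.

ASSUMPTION 3. There are $\Gamma\ge1$ and a probability measure $\lambda$ on $\mathbb R$ with $\int|t|\,d\lambda\le\Gamma$ such that, for every $V$ in the real span of $P_1,\dots,P_m$,

$$(4)\qquad \|V-\operatorname{tr}(\rho V)I\|_\rho^2\le\Gamma\sum_{A\in\mathcal A}\int\|[V,A(t)]\|_\rho^2\,d\lambda(t).$$

The measure $\lambda$ need not be known. The inequality is required only for local observables, and only for the true state. Section 4 relates it to the mixing of Gibbs samplers.

2.4. *Zero temperature.* Here the penalty alone is enough, because $H-E$ vanishes on $\rho$.

THEOREM 1. *Let Assumptions 1 and 2 hold. From single-qubit measurements on*

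$$n\le Cm^4R^4\gamma^{-4}\varepsilon^{-2}\log(2m/\alpha)$$

*copies, and in classical time polynomial in $n$ and $p$, one can compute a $2k$-local Hamiltonian $W$ such that, with probability at least $1-\alpha$,*

$$(5)\qquad W\succeq\gamma^2(I-\Pi),\qquad \operatorname{tr}(\rho W)\le\varepsilon\gamma^2,\qquad \|W\|\le6(m+1)R^2 .$$

*If $\Pi=|\psi\rangle\langle\psi|$, then $W$ has a unique ground state $\hat\psi$, its gap is at least $(1-\varepsilon)\gamma^2$, and $|\langle\psi,\hat\psi\rangle|^2\ge1-\varepsilon$. For $\Pi$ of any rank, the Gibbs state $\hat\rho$ of $\gamma^{-2}(p+\log(1/\varepsilon))W$ satisfies $D(\rho\|\hat\rho)\le\varepsilon(p+1+\log(1/\varepsilon))$.*

Passing from $H$ to $(H-E)^2$ is a familiar device. The point is that this square can be dominated without identifying $H$. Unlike in [2, 26], no condition on the spectrum of $\Sigma$ is needed.

2.5. *Positive temperature.* It remains to find the vector $\bar\theta$ in Proposition 2. For a candidate $\theta'$, let $H'=H(\theta')$ and $MX=[H',X]$. For $A\in\mathcal A$ put $a_t=e^{itM}A$, and let $w(t)=\frac12\operatorname{sech}(\pi t/2)$. With $\{X,Y\}=XY+YX$, define the score of $A$ by

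$$(6)\qquad g^A_j(\theta')=\frac12\int w(t)\operatorname{Re}\operatorname{tr}\rho\Big(\big\{[P_j,a_t]^*,\tanh(M/2)a_t\big\}-\big[[P_j,a_t]^*,a_t\big]\Big)\,dt .$$

For diagonal Hamiltonians and $A=X_i$, this is proportional to the gradient of the logistic regression of spin $i$ on the others. One further score measures the failure of $H'$ to commute with $\rho$:

$$g^0_j(\theta')=-\operatorname{tr}\rho\,[H',[P_j,H']],\qquad g=g^0+\sum_{A\in\mathcal A}g^A .$$

We do not show that $g$ is the gradient of a loss. The following property is enough.

PROPOSITION 3. *Let $\rho$ be the Gibbs state of $H$ and let Assumptions 1 and 3 hold. If $\|\theta'\|_1\le R$, then $\langle g(\theta'),\theta'-\theta\rangle\ge0$ and*

$$\operatorname{Var}_\rho(H-H')\le Cs\Gamma^2R^3\,\langle g(\theta'),\theta'-\theta\rangle^{1/4}.$$

Testing equilibrium with operators evolved under a candidate Hamiltonian goes back to [7]. Related tests appear in [4, 12], and stochastic descent is used in [28]. The use of a monotone score follows the classical analysis in [18]. What matters here is that the loss in Proposition 3 is only polynomial in $R$.

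The estimator runs projected stochastic descent along $g$ on the ball $\|\theta'\|_1\le R$, with one copy per step. It takes the average iterate as $\bar\theta$ and returns (3).

THEOREM 2. *Let $\rho$ be the Gibbs state of $H$ and let Assumptions 1 and 3 hold. A quantum algorithm using*

$$n\le C(ms)^{10}R^{30}\Gamma^{16}\varepsilon^{-16}\log(2m/\alpha)$$

*copies, and time polynomial in $n$ and $p$, returns a $2k$-local Hamiltonian whose Gibbs state satisfies $D(\rho\|\hat\rho)\le\varepsilon$ with probability at least $1-\alpha$. Its coefficients are polynomially bounded.*

We have not tried to optimize the exponents. Theorems 1 and 2 return a Hamiltonian, not a circuit that prepares the state. We do not know whether the locality $2k$ can be reduced to $k$.

**3. Intractability in general.** Assumption 3 lets local information fix the relative weights of different regions of the state space. Without it, finding these weights can require the entropy of a region, and samples need not reveal that entropy to an efficient observer. We make this precise under the learning with errors assumption [27], with subexponential modulus.

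ASSUMPTION 4. There is $c\in(0,1)$ with the following property. Let $q=2^{\lceil N^c\rceil}$ and let $\ell'$ be polynomial in $N$. No quantum polynomial-time algorithm distinguishes, with nonnegligible advantage, a uniform matrix in $\mathbb Z_q^{N\times\ell'}$ from a *noisy* one. A noisy matrix has uniform first $N-1$ rows $\bar{\mathbf A}$ and last row $x^T\bar{\mathbf A}+e^T$. Here $x$ is uniform, and $e$ has independent rounded Gaussian entries of standard deviation $N$.

The next result allows far more general output than Section 2 produces. Call $\hat H$ *admissible* if it is a real combination of Pauli strings, of any locality, whose coefficients have polynomial $\ell_1$-norm. A diagonal Hamiltonian whose entries are computed by a given circuit is also admissible.

THEOREM 3. *Let Assumption 4 hold. Consider the diagonal $2$-local Hamiltonians of bounded degree with $\|\theta\|_1\le Cp^2$. No quantum algorithm running in time polynomial in $p$ can, for every such $H$, take copies of $\rho$ and return with probability at least $2/3$ an admissible $\hat H$ whose Gibbs state is within trace distance $10^{-3}$ of $\rho$.*

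Thus, under Assumption 4, the result of [5] has no polynomial-time counterpart. Classical Ising models cannot be learned in total variation in polynomial time either, even if any efficiently computable energy function is allowed as output. The proof uses the homomorphic evaluation of [14] and the gadget trapdoors of [23]. They are combined with an encrypted pseudorandom function, in the manner of the signatures of [6].

**4. Examples.** We describe three situations in which Assumption 3 holds.

*Gibbs samplers.* The Dirichlet form of the sampler of [8] is

$$\sum_{A}\iint f(t)h(\omega)\,\|[\hat A(\omega,t),X]\|_\rho^2\,dt\,d\omega ;$$

see [9]. Here $f$ has exponential tails, $h$ is bounded, and $\hat A(\omega,t)$ is the Fourier transform of $A(t+\cdot)$ under a Gaussian window. By Plancherel's theorem in $\omega$, this form is at most a constant times the sum in (4), where $\lambda$ is proportional to the convolution of $f$ with the squared window. A spectral gap $\Delta$ therefore gives $\Gamma=O(1+1/\Delta)$. Whenever this sampler has an inverse polynomial gap, the state can be learned in polynomial time, whatever the temperature.

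*Classical models.* Let all $P_j$ be diagonal, $\mathcal A=\{X_1,\dots,X_p\}$ and $\lambda=\delta_0$. The sum in (4) is then

$$\sum_i\sum_x\sqrt{\rho(x)\rho(x^i)}\,\big(V(x)-V(x^i)\big)^2,$$

where $x^i$ is $x$ with spin $i$ flipped. It dominates the Dirichlet form of Glauber dynamics, so a Poincaré inequality for that dynamics suffices. This covers, for instance, the Ising models of [13], whose external fields are arbitrary.

*Strong fields.* Let $H=\sum_ih_iZ_i$, let $\mathcal A$ be the single-qubit Pauli matrices, and let $\lambda=\delta_0$. Consider one qubit, with probabilities $\rho_0,\rho_1$, and a matrix $V$ with rows $(a,b)$ and $(c,d)$. The left-hand side of (4) equals

$$\rho_0\rho_1|a-d|^2+\sqrt{\rho_0\rho_1}\,(|b|^2+|c|^2).$$

The commutators with $X$ and $Z$ dominate the two terms. The inequality tensorizes, so $\Gamma=1$ for all fields. Yet distinguishing $h_1=\beta$ from $h_1=2\beta$ takes $e^{\Omega(\beta)}$ copies. Theorem 2 therefore applies where no method based on estimating $\theta$ can be efficient.

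## APPENDIX: PROOFS

**A.1. Notation and auxiliary results.** Let $\rho$ be the Gibbs state of $H$. Matrix entries are taken in an eigenbasis of $H$, with energies $E_a$ and probabilities $\rho_a$. Put

$$\nu_{ab}=E_a-E_b,\qquad \mu_{ab}=\tfrac12(\rho_a+\rho_b),\qquad LX=[H,X],$$

so that $L$ multiplies $X_{ab}$ by $\nu_{ab}$. Define

$$(X,Y)=\sum_{a,b}\mu_{ab}\overline{X_{ab}}\,Y_{ab}=\tfrac12\operatorname{tr}\rho\{X^*,Y\},\qquad \|X\|_{\min}^2=\sum_{a,b}\min(\rho_a,\rho_b)|X_{ab}|^2 .$$

Since $(\rho_b-\rho_a)/(\rho_b+\rho_a)=\tanh(\nu_{ab}/2)$,

$$(\mathrm{A.1})\qquad \tfrac12\operatorname{tr}\rho[X^*,Y]=(X,\tanh(L/2)Y).$$

We also have $\|X\|_\rho^2=\sum\sqrt{\rho_a\rho_b}\,|X_{ab}|^2$. The Cauchy–Schwarz inequality gives

$$(\mathrm{A.2})\qquad \|X\|_{\min}\le\|X\|,\qquad \|X\|_\rho^2\le\sqrt2\,\|X\|_{\min}\|X\| .$$

Let $\partial$ be the union of the two lines $\operatorname{Im}z=\pm\pi/4$.

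LEMMA A.1. *If $F$ is analytic on a neighborhood of the strip $|\operatorname{Im}z|\le\pi/4$ and bounded on the strip, then for real $\omega$,*

$$F(\omega)=\frac1{2\pi}\int_\partial F(z)\operatorname{sech}(\bar z-\omega)\,|dz| .$$

PROOF. Apply the residue theorem to $F(z)/\sinh(z-\omega)$ on the strip. On the line $\operatorname{Im}z=\pm\pi/4$ we have $\sinh(z-\omega)=\pm i\cosh(\bar z-\omega)$. $\square$

LEMMA A.2. *Let $\|\theta\|_1,\|\theta'\|_1\le R$ with $R\ge1$. Put $V=H-H'$ and $Q_A=\langle g^A(\theta'),\theta'-\theta\rangle$. Then $Q_A\ge0$, and for all $\tau\in(0,1]$,*

$$\|[V,A]\|_{\min}\le C\tau^{-1}(RQ_A)^{1/2}+8R^2\tau .$$

PROOF. By (6) and (A.1),

$$Q_A=\int w(t)\operatorname{Re}\big((L-M)a_t,\ (\tanh(L/2)-\tanh(M/2))a_t\big)\,dt .$$

Write $A$ as a finite sum $\sum_\omega A_\omega$ with $MA_\omega=\omega A_\omega$ and $\omega$ real. Fix an entry $(a,b)$, write $\nu=\nu_{ab}$, and set

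$$y_\omega=(\nu-\omega)(A_\omega)_{ab},\qquad h(z)=\frac{\tanh(\nu/2)-\tanh(z/2)}{\nu-z}.$$

The $(a,b)$ entries of the two operators in the inner product are $\sum e^{it\omega}y_\omega$ and $\sum e^{it\omega}h(\omega)y_\omega$. Since $\int w(t)e^{itx}dt=\operatorname{sech}x$, we get $Q_A=\sum_{a,b}\mu_{ab}Q_{ab}$ with

$$Q_{ab}=\operatorname{Re}\sum_{\omega,\omega'}\overline{y_{\omega'}}\,y_\omega\,h(\omega)\operatorname{sech}(\omega-\omega').$$

Let $Y(z)=\sum_\omega y_\omega\operatorname{sech}(\bar z-\omega)$. Lemma A.1, applied to $h(z)\operatorname{sech}(z-\omega')$, gives

$$(\mathrm{A.3})\qquad Q_{ab}=\frac1{2\pi}\int_\partial\operatorname{Re}h(z)\,|Y(z)|^2\,|dz| .$$

We next bound $\operatorname{Re}h$ from below, starting from

$$h(z)=\tfrac12\int_0^1\operatorname{sech}^2\big(((1-r)\nu+rz)/2\big)\,dr .$$

If $|\operatorname{Im}\zeta|\le\pi/8$, then $|\arg\cosh\zeta|\le\pi/8$ and $|\cosh\zeta|\le\cosh(\operatorname{Re}\zeta)$. Hence $\operatorname{Re}h(z)\ge h(x)/\sqrt2$ for $z\in\partial$ with real part $x$. Put $u=\nu/2$ and $v=x/2$. Using $\cosh v\le2\cosh u\cosh(u-v)$ and $\tanh r\ge r/(1+r)$ for $r\ge0$,

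$$h(x)=\frac{\sinh(u-v)}{2(u-v)\cosh u\cosh v}\ge\frac1{4\cosh^2u\,(1+|u-v|)} .$$

Thus $Q_{ab}\ge0$. As $|\nu|\le2R$, we also have $1/\operatorname{Re}h(z)\le Ce^{|\nu|}(R+|x|)$ on $\partial$.

Let $\varphi(z)=e^{-\tau^2z^2/2}$ and $X=[V,\varphi(M)A]=(L-M)\varphi(M)A$. By Lemma A.1,

$$X_{ab}=\sum_\omega\varphi(\omega)y_\omega=\frac1{2\pi}\int_\partial\varphi(z)Y(z)\,|dz| .$$

On $\partial$ we have $|\varphi|^2\le2e^{-\tau^2x^2}$. The Cauchy–Schwarz inequality and (A.3) yield

$$|X_{ab}|^2\le Q_{ab}\cdot\frac1{2\pi}\int_\partial\frac{|\varphi|^2}{\operatorname{Re}h}\,|dz|\le Ce^{|\nu|}R\tau^{-2}Q_{ab}.$$

Now $e^{|\nu|}\min(\rho_a,\rho_b)=\max(\rho_a,\rho_b)\le2\mu_{ab}$. Summing over the entries gives $\|X\|_{\min}^2\le CR\tau^{-2}Q_A$.

Finally, $\varphi(M)A$ is the average of $a_t$ over $t\sim\mathcal N(0,\tau^2)$, and $\|a_t-A\|\le2R|t|$. Since $\|V\|\le2R$, we obtain $\|X-[V,A]\|\le8R^2\tau$. The claim follows from (A.2). $\square$

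LEMMA A.3. *Let $T$ be a set of basis vectors, with projector $\Pi_T$, and suppose $\rho\succeq\Pi_T/(3|T|)$. Let $\hat\rho$ be within trace distance $10^{-3}$ of $\rho$. If the observable $\hat\rho$ is measured on a uniformly random element of $T$, the outcome lies in $[10^{-3}/|T|,\,10^3/|T|]$ with probability at least $0.92$.*

PROOF. At most $10^{-3}|T|$ eigenvalues exceed $10^3/|T|$, so such an outcome has probability at most $10^{-3}$. Let $F$ project onto the eigenvalues below $10^{-3}/|T|$, and let $r=\operatorname{tr}(F\Pi_T)/|T|$. The operator $O=F\Pi_TF$ satisfies $0\preceq O\preceq I$ and $\operatorname{tr}(\hat\rho O)\le10^{-3}$. Therefore

$$2\cdot10^{-3}\ge\operatorname{tr}(\rho O)\ge\frac{\operatorname{tr}\big((\Pi_TF\Pi_T)^2\big)}{3|T|}\ge\frac{r^2}3 ,$$

and $r<0.078$. $\square$

PROOF OF PROPOSITION 1. Each entry of $\hat\Sigma$ is an unbiased average of independent variables bounded by $9^k$. By the inequalities of Hoeffding and Bonferroni, all entries are within $\eta/(m+1)$ of their means with probability at least $1-\alpha$. On this event $\|\hat\Sigma-\Sigma\|\le\eta$, so

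$$\Sigma+\eta I\preceq K^{-1}\preceq\Sigma+3\eta I .$$

Since $v^T\Sigma v=\operatorname{tr}(\rho V^2)\ge0$, it follows that $K\succ0$, that $\|K\|\le1/\eta$, and that $\operatorname{tr}(\rho\Phi)=\operatorname{tr}(K\Sigma)\le m+1$.

The linear map $B\mapsto\sum B_{ij}P_iP_j$ sends $vv^T$ to $V^2$. It therefore preserves the semidefinite order on real symmetric matrices, and in particular $\Phi\succeq0$. Applying it to $vv^T\preceq(v^TK^{-1}v)K$ gives (2). $\square$

PROOF OF PROPOSITION 2. Let $V=H-H(\bar\theta)$, $b=\operatorname{tr}(\rho V)$ and $\tilde V=V-bI$. The coefficient vector of $\tilde V$ has squared norm at most $8R^2$. By (2), $\tilde V^2\preceq\varepsilon^2\Phi/(m+1)$. Hence

$$\tilde V\preceq\frac\varepsilon2I+\frac{\tilde V^2}{2\varepsilon}\preceq\frac\varepsilon2I+\frac{\varepsilon}{2(m+1)}\Phi ,$$

which says that $\hat H\succeq H-(b+\varepsilon/2)I$. By monotonicity of eigenvalues,

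$$\log\operatorname{tr}e^{-\hat H}-\log\operatorname{tr}e^{-H}\le b+\varepsilon/2 .$$

On the other hand, $\operatorname{tr}\rho(\hat H-H)\le-b+\varepsilon/2$. The sum of the two left-hand sides is $D(\rho\|\hat\rho)$. $\square$

PROOF OF THEOREM 1. Apply Proposition 1 with $\eta=\varepsilon\gamma^2/(6(m+1)R^2)$, and let $W=6\eta R^2\Phi$. The operator $V=H-EI$ has $\operatorname{tr}(\rho V^2)=0$, and its coefficient vector has squared norm at most $2R^2$. By (2),

$$W\succeq(H-EI)^2\succeq\gamma^2(I-\Pi).$$

Also $\operatorname{tr}(\rho W)\le6\eta R^2(m+1)=\varepsilon\gamma^2$. Since $K\preceq I/\eta$, we have $\Phi\preceq(m+1)I/\eta$. This proves (5).

Suppose that $\Pi$ has rank one. By (5) and the min-max principle, the smallest eigenvalue of $W$ is at most $\varepsilon\gamma^2$ and the next is at least $\gamma^2$. Moreover,

$$\gamma^2(1-|\langle\psi,\hat\psi\rangle|^2)\le\langle\hat\psi,W\hat\psi\rangle\le\varepsilon\gamma^2 .$$

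For general $\Pi$, put $t=\gamma^{-2}(p+\log(1/\varepsilon))$. Then $\operatorname{tr}e^{-tW}\le\operatorname{tr}\Pi+2^pe^{-t\gamma^2}\le(1+\varepsilon)\operatorname{tr}\Pi$. It follows that

$$D(\rho\|\hat\rho)=t\operatorname{tr}(\rho W)+\log\frac{\operatorname{tr}e^{-tW}}{\operatorname{tr}\Pi}\le\varepsilon t\gamma^2+\varepsilon .\qquad\square$$

PROOF OF PROPOSITION 3. Let $V=H-H'$ and $Q_0=\langle g^0(\theta'),\theta'-\theta\rangle=\operatorname{tr}\rho[H',[H,H']]$. We have $H'_{ab}=-V_{ab}$ whenever $\nu_{ab}\ne0$. By (A.1),

$$(\mathrm{A.4})\qquad Q_0=2\sum\mu_{ab}\,\nu_{ab}\tanh(\nu_{ab}/2)\,|V_{ab}|^2\ge\frac12\sum\mu_{ab}\min(1,\nu_{ab}^2)|V_{ab}|^2 .$$

Thus $\delta=\langle g(\theta'),\theta'-\theta\rangle=Q_0+\sum_AQ_A$ is a sum of nonnegative terms. If $\delta>1$, the claim follows from $\operatorname{Var}_\rho(V)\le4R^2$. Assume $\delta\le1$.

Lemma A.2 with $\tau=\delta^{1/4}$, or with $\tau\to0$ if $\delta=0$, gives $\|[V,A]\|_{\min}\le CR^2\delta^{1/4}$. By (A.2),

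$$\|[V,A]\|_\rho^2\le CR^3\delta^{1/4}.$$

We extend this bound to $A(t)$. Let $Y=V(-t)-V$, which is Hermitian with $\|Y\|\le4R$. The norm $\|\cdot\|_\rho$ is invariant under time evolution and under taking adjoints. Hence

$$\|[V,A(t)]\|_\rho=\|[V(-t),A]\|_\rho\le\|[V,A]\|_\rho+2\|YA\|_\rho .$$

With $\|\cdot\|_2$ the Hilbert–Schmidt norm,

$$\|YA\|_\rho^2=\operatorname{tr}(\rho^{1/2}AY\rho^{1/2}YA)\le\|\rho^{1/2}AY\|_2\|\rho^{1/2}YA\|_2\le4R\,\|\rho^{1/2}Y\|_2 .$$

By (A.4),

$$\|\rho^{1/2}Y\|_2^2=\sum\mu_{ab}|e^{-it\nu_{ab}}-1|^2|V_{ab}|^2\le2(4+t^2)\delta .$$

It follows that $\|[V,A(t)]\|_\rho^2\le CR^3(1+|t|)\delta^{1/4}$. Assumption 3 now gives

$$\|V-\operatorname{tr}(\rho V)I\|_\rho^2\le Cs\Gamma^2R^3\delta^{1/4}.$$

Finally, $\sqrt{\rho_a\rho_b}=\mu_{ab}\operatorname{sech}(\nu_{ab}/2)$. Using (A.4) once more,

$$\operatorname{Var}_\rho(V)-\|V-\operatorname{tr}(\rho V)I\|_\rho^2=\sum\mu_{ab}\big(1-\operatorname{sech}(\nu_{ab}/2)\big)|V_{ab}|^2\le2\delta .\qquad\square$$

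PROOF OF THEOREM 2. Let $\delta_0=(\varepsilon^2/(C_0ms\Gamma^2R^3))^4$, where $C_0$ is a sufficiently large constant.

*Measuring the score.* Put $\kappa(r)=\pi^{-1}\log\coth(\pi|r|/2)$. This function is nonnegative, has integral $1/2$, and satisfies $\tanh(\omega/2)=\omega\int\kappa(r)e^{ir\omega}dr$. The last identity follows by partial integration from $\int_0^\infty\sin(\omega r)/\sinh(\pi r)\,dr=\frac12\tanh(\omega/2)$. Therefore

$$\tanh(M/2)a_t=\int\kappa(r)\sum_l\theta'_l\,e^{i(t+r)M}[P_l,A]\,dr .$$

Expand all commutators and anticommutators in $g_j$. This writes $g_j$ as a linear combination of terms $\operatorname{Re}\operatorname{tr}(\rho U)$, with total absolute weight at most $4R^2+s(2R+2)\le8sR^2$. Each $U$ is a product of a bounded number of Pauli strings and evolutions under the known Hamiltonian $H'$.

Choose $j$ uniformly, and choose a term with probability proportional to its absolute weight. A Hadamard test on one copy gives a sign with mean $\operatorname{Re}\operatorname{tr}(\rho U)$. After rescaling, we obtain an unbiased estimate $\hat g$ of $g(\theta')$ with one nonzero coordinate and $\|\hat g\|_2\le B:=8msR^2$.

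The densities $w$ and $2\kappa$ have exponential tails. We may therefore discard times larger than $C\log(BR/\delta_0)$, discretize the others, and implement the evolutions by a product formula [21]. At polynomial cost, the resulting bias is at most $\delta_0/(4R)$ in every coordinate.

*Descent.* Start at $\theta^{(1)}=0$. Let $\theta^{(i+1)}$ be the Euclidean projection of $\theta^{(i)}-R\hat g^{(i)}/(B\sqrt{n_1})$ onto the $\ell_1$-ball of radius $R$. This ball contains $\theta$. Expanding $\|\theta^{(i+1)}-\theta\|_2^2$ and summing, as in [29], gives

$$\sum_{i=1}^{n_1}\langle\hat g^{(i)},\theta^{(i)}-\theta\rangle\le RB\sqrt{n_1}.$$

Each summand has absolute value at most $2RB$. Its conditional mean is within $\delta_0/2$ of $\langle g(\theta^{(i)}),\theta^{(i)}-\theta\rangle$. By Azuma's inequality, with probability at least $1-\alpha/2$,

$$\frac1{n_1}\sum_i\langle g(\theta^{(i)}),\theta^{(i)}-\theta\rangle\le CRB\sqrt{\frac{\log(2/\alpha)}{n_1}}+\frac{\delta_0}2 .$$

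The right-hand side is at most $\delta_0$ for $n_1=\lceil CR^2B^2\delta_0^{-2}\log(2/\alpha)\rceil$.

*Correction.* The variance is convex in $\theta'$, and $x\mapsto x^{1/4}$ is concave. By Proposition 3, the average iterate $\bar\theta$ satisfies

$$\operatorname{Var}_\rho(H-H(\bar\theta))\le Cs\Gamma^2R^3\delta_0^{1/4}\le\frac{\varepsilon^2}{2(m+1)} .$$

Compute $\Phi$ from further copies, with failure probability $\alpha/2$, and apply Proposition 2. The total number of copies is as stated, and $\|K\|\le1/\eta$ bounds the coefficients of $\hat H$. $\square$

PROOF OF THEOREM 3. We construct a set $S$ with an efficient membership test, whose size cannot be estimated even from uniform samples. We then encode it in an Ising model. "Negligible" refers to the parameter $N$ of Assumption 4.

*Construction.* Assumption 4 gives a pseudorandom generator. By [15], there is then a function $F_\zeta:\{0,1\}^r\to\{0,1\}^r$, with key $\zeta\in\{0,1\}^r$, that is pseudorandom against quantum algorithms making classical queries. For a bit $b$ and $u=(u',u'')\in\{0,1\}^{2r}$, define

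$$f(u)=1\quad\Longleftrightarrow\quad b=1\ \text{ or }\ u''=F_\zeta(u').$$

Take $r=\lceil N^{c'}\rceil$, with $c'>0$ so small that $f$, as a function of $(b,\zeta,u)$, has a NAND circuit of size at most $N^{c/2}$.

Let $\ell=N\log_2q$ and $\mathbf G=I_N\otimes(1,2,\dots,q/2)$. Write $\mathbf G^{-1}(\cdot)$ for binary expansion, so that $\mathbf G\,\mathbf G^{-1}(\mathbf C)=\mathbf C$. Draw a noisy matrix $\mathbf A\in\mathbb Z_q^{N\times3\ell}$ and a uniform key $\zeta$. For each bit $\xi_i$ of $(b,\zeta)$, publish

$$\mathbf C_i=\mathbf A\mathbf R_i+\xi_i\mathbf G,\qquad \mathbf R_i\text{ uniform in }\{0,1\}^{3\ell\times\ell}.$$

Represent each bit $u_i$ by $u_i\mathbf G$. Evaluate the circuit by assigning $\mathbf G-\mathbf C\,\mathbf G^{-1}(\mathbf C')$ to a gate with inputs $\mathbf C=\mathbf A\mathbf R+\xi\mathbf G$ and $\mathbf C'=\mathbf A\mathbf R'+\xi'\mathbf G$. This matrix equals

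$$-\mathbf A(\mathbf R\,\mathbf G^{-1}(\mathbf C')+\xi\mathbf R')+(1-\xi\xi')\mathbf G .$$

From the public data one thus computes $\mathbf C_u=\mathbf A\mathbf R_u+f(u)\mathbf G$. The entries of $\mathbf R_u$ are bounded in absolute value by $\Lambda=(\ell+1)^{N^{c/2}}$.

Put $\mathbf M_u=[\mathbf A\mid\mathbf C_u]$ and $y=(0,\dots,0,q/2)^T$. Let $\mathcal B=\{-J,\dots,J-1\}^{4\ell}$ with $J=2^{\lceil N^{2c/3}\rceil}$. Define

$$S_u=\{\sigma\in\mathcal B:\mathbf M_u\sigma=y\bmod q\},\qquad S=\{(u,\sigma):\sigma\in S_u\}.$$

*Size and sampling.* Suppose $f(u)=1$; the matrix $\mathbf A$ may be arbitrary here. For $v\in\mathbb Z_q^N$, the vector $d(v)=(-\mathbf R_u\mathbf G^{-1}(v),\mathbf G^{-1}(v))$ satisfies $\mathbf M_ud(v)=v$. Its entries are at most $\ell\Lambda$ in absolute value, and $\ell^2\Lambda/J$ is negligible.

Draw $z$ uniformly from $\mathcal B$ and return $\sigma=z+d(y-\mathbf M_uz)$. On $\mathbb Z^{4\ell}$, every solution $\sigma$ has exactly $q^N$ preimages under this map, namely the points $\sigma-d(v)$. For $\sigma\in S_u$ they lie in $\mathcal B$ enlarged by $\ell\Lambda$, so $q^N|S_u|\le(1+\text{negligible})|\mathcal B|$. For $\sigma$ in $\mathcal B$ shrunk by $\ell\Lambda$, they all lie in $\mathcal B$. The output falls in this smaller box except with negligible probability. Hence

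$$|S_u|=(1\pm\text{negligible})\,|\mathcal B|q^{-N},$$

and the output is within negligible distance of uniform on $S_u$.

Suppose next that $f(u)=0$ and $\mathbf A$ is noisy. Except with negligible probability, $\|e\|_\infty\le N^2$. Split $\sigma=(\sigma_1,\sigma_2)$ according to the two blocks of $\mathbf M_u$. Multiplying $\mathbf M_u\sigma=y$ on the left by $(-x^T,1)$ gives

$$e^T(\sigma_1+\mathbf R_u\sigma_2)=q/2\bmod q .$$

The left-hand side has absolute value $2^{O(N^{2c/3})}<q/2$, so $S_u$ is empty.

There are $2^{(1+b)r}$ values of $u$ with $f(u)=1$. Consequently,

$$(\mathrm{A.11})\qquad \log|S|=\log(|\mathcal B|q^{-N})+(1+b)\,r\log2+o(1).$$

Up to negligible error, a uniform element of $S$ is obtained by drawing $u$ uniformly subject to $f(u)=1$ and running the sampler above.

*The bit $b$ is hidden.* Give an observer the public data and polynomially many such samples. Starting from $b=0$, make four changes.

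1. Replace $\mathbf A$ by a uniform matrix. This is undetectable by Assumption 4, because the remaining data can be generated efficiently from $\mathbf A$.
2. Let the $\mathbf C_i$ encode $(1,\zeta')$ for an independent key $\zeta'$, still drawing $u=(u',F_\zeta(u'))$. The map $v\mapsto\mathbf Av$ is a universal hash from $3\ell$ bits to $\ell$ bits. By the leftover hash lemma, the public data are negligibly close to uniform, whatever they encode. Given these data and $u$, the vector $\sigma$ is negligibly close to uniform on $S_u$, both before and after the change. The change is therefore statistically negligible.
3. Draw $u$ uniformly. The key $\zeta$ was by now used only to compute $u''$, and the values $u'$ are distinct except with negligible probability. The change is undetectable by pseudorandomness.
4. Make $\mathbf A$ noisy again, as in the first step.

The result is the experiment with $b=1$. Thus no quantum polynomial-time observer can find $b$ with nonnegligible advantage.

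*The Ising model.* From the public data, build a NAND circuit of polynomial size and bounded fan-out, with inputs $(z,u,\sigma)$, where $z$ is now a single bit. It accepts the all-zero input, and the inputs with $z=1$ and $(u,\sigma)\in S$, and no others. Introduce one binary variable for each input bit and each gate, $p$ in total. A gate with inputs $x_1,x_2$ and output $x_3$ receives the penalty

$$x_1x_2-2(x_1+x_2)(1-x_3)+3(1-x_3).$$

It is zero if the gate is evaluated correctly, and at least one otherwise. Let $H_0$ be the sum of these penalties and of one minus the output variable. Put

$$H=3p\,H_0+z\log|S| .$$

Up to an additive constant, this is a diagonal $2$-local Hamiltonian of bounded degree with $\|\theta\|_1\le Cp^2$.

The configuration $x^0$ that extends the all-zero input has weight one. The configurations that extend elements of $S$ have equal weights, which sum to one. All others together have weight at most $2^pe^{-3p}$. Hence $\rho$ is exponentially close to the equal mixture of $x^0$ and the uniform distribution on the extensions of $S$. The observer can produce copies of this mixture from the samples, without knowing $|S|$.

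Suppose that a learner as in the theorem exists. The observer runs it and obtains $\hat H$. Let $x^1$ be the extension of a fresh sample from $S$. The observer measures $\hat H$ on $x^0$ and on $x^1$, each to accuracy one, with total failure probability at most $0.01$. For admissible $\hat H$ this takes polynomial time, by phase estimation or by direct evaluation.

Measuring $\hat H$ is the same as measuring $\hat\rho$, and an energy $\hat E$ corresponds to the eigenvalue $e^{-\hat E}/\operatorname{tr}e^{-\hat H}$. Apply Lemma A.3 to $\{x^0\}$ and to the extensions of $S$. With probability at least $\frac23(0.84-0.01)-o(1)>0.55$, the difference of the two measured energies is within $16$ of $\log|S|$. By (A.11), this determines $b$ for large $N$, contradicting the fact that $b$ is hidden. $\square$
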